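# The Pan–Rong conjecture: a counterexample in dimension six and virtual abelianness in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which groups are fundamental groups of open manifolds with nonnegative Ricci curvature whose universal cover has Euclidean volume growth. They are exactly the virtually abelian groups of finite Prüfer rank. The index of the abelian subgroup is bounded in terms of the dimension and the volume growth constant, as Pan conjectured. On the other hand, $\mathbb Q$ occurs in dimension six. Thus the finite generation conjecture of Pan and Rong, known for $n\le5$, fails for every $n\ge6$.

## 1. Introduction

A complete $n$-manifold with $\operatorname{Ric}\ge0$ has *Euclidean volume growth with constant* $v>0$ if $\operatorname{vol}B_r(o)\ge vr^n$ for all $r>0$. Its fundamental group is then finite [Li, An].

Milnor conjectured that every open manifold with $\operatorname{Ric}\ge0$ has finitely generated fundamental group. This is true for $n\le3$ (see [Liu]). It is false for $n\ge6$ by Bruè–Naber–Semola [BNS1, BNS2], and for $n=4,5$ by Wu–Yan [WY].

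Pan and Rong [PR] conjectured that finite generation does hold when the *universal cover* has Euclidean volume growth. In Pan's stronger form of the conjecture [Pa2], the group also has an abelian subgroup of index at most $C(n,v)$. The best previous results are these:

- Pan proved finite generation when the cover has a unique asymptotic cone [Pa1], and the index bound when the escape rate is not maximal [Pa3].
- H. Huang and X.-T. Huang proved both statements for $n=4$ [HH].
- H. Huang proved finite generation and virtual abelianness for $n=5$, and the index bound for $n=6$ [Hu].

We settle both statements in all remaining dimensions.

**Theorem A.** *There is a complete simply connected $5$-manifold $N$ with $\operatorname{Ric}>0$ and Euclidean volume growth on which $\mathbb Q/\mathbb Z$ acts isometrically and properly discontinuously. Consequently, for every $n\ge6$ there is an open $n$-manifold with $\operatorname{Ric}\ge0$ and fundamental group $\mathbb Q$ whose universal cover has Euclidean volume growth.*

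By [HH, Hu], the dimension six is optimal.

**Theorem B.** *Let $M$ be an open $n$-manifold with $\operatorname{Ric}\ge0$ whose universal cover has Euclidean volume growth with constant $v$. Then $\pi_1(M)$ has an abelian subgroup of index at most $C(n,v)$, and this subgroup embeds in $\mathbb Q^n\oplus(\mathbb Q/\mathbb Z)^n$.*

**Theorem C.** *A group is the fundamental group of an open manifold with $\operatorname{Ric}\ge0$ whose universal cover has Euclidean volume growth if and only if it has a finite-index subgroup that embeds in $\mathbb Q^k\oplus(\mathbb Q/\mathbb Z)^k$ for some $k$.*

The preprint [Ch] claims finite generation and virtual abelianness in all dimensions. The later paper [Hu] lists the conjecture as open, and Theorem A contradicts the claim. Inequality (2.3) of [Ch] assumes that pointed Gromov–Hausdorff closeness of an orbit to $\mathbb R^t$ survives shrinking the metric. This fails for $t=0$ and an orbit consisting of a few widely separated points.

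**Idea of the construction.** We follow the tree-like scheme of [BNS1]. A compact piece $N_{j+1}$ is built from several copies of $N_j$, permuted by a larger group of roots of unity. The boundary of $N_j$ is a $4$-sphere on which a root of unity $\gamma$ acts with weights $(\gamma,1)$. This allows branching with arbitrarily small loss of volume (§3).

After branching, the weights are $(\gamma,\gamma^m)$, and no equivariant isotopy can reset them. We change the topology of the boundary instead:
$$S^4\rightsquigarrow\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2\rightsquigarrow S^4 .$$
This round trip increases $m$ by one (§5). The key point is that the change of topology can be hidden in thin tubes, so that it also loses arbitrarily little volume (§4).

The proof of Theorem B, in §7, is independent of the construction.

All actions below are isometric. The torus $T=S^1\times S^1$ acts on $\mathbb R^5=\mathbb C\times\mathbb C\times\mathbb R$ in the standard way, and $S^4$ denotes the round sphere with this action. The group of $k$-th roots of unity is $\mu_k$.

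## 2. Gluing tools

For $g=dr^2+g_r$, the second fundamental form of a level set with respect to $\partial_r$ is $\frac12g_r'$, and
$$
\begin{aligned}
\operatorname{Ric}(\partial_r,\partial_r)&=-\tfrac12\operatorname{tr}g_r''+\tfrac14|g_r'|^2,\\
\operatorname{Ric}(\partial_r,\cdot)|_{\rm tan}&=\tfrac12(\operatorname{div}g_r'-d\operatorname{tr}g_r'),\\
\operatorname{Ric}|_{\rm tan}&=\operatorname{Ric}(g_r)-\tfrac12g_r''+\tfrac12g_r'g_r^{-1}g_r'-\tfrac14(\operatorname{tr}g_r')g_r'.
\end{aligned}\tag{2.1}
$$
The three lemmas of this section are essentially known. We prove the versions we need.

**Lemma 2.1** (Perelman [Pe]). *Glue two manifolds with $\operatorname{Ric}>\lambda$ by an isometry of compact boundary components. Suppose the sum $B$ of the outward second fundamental forms is nonnegative. Then the metric can be smoothed, keeping $\operatorname{Ric}>\lambda$, by an arbitrarily $C^0$-small change in an arbitrarily small neighborhood of the seam. This can be done equivariantly and in compact smooth families. If the glued metric is already smooth, the change is $C^\infty$-small.*

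*Proof.* Write the metric as $dr^2+g_r$, where $r$ is the signed distance to the seam. The one-sided derivatives at $0$ satisfy $g'_--g'_+=2B$. Let $\rho$ be an even mollifier supported in $[-\sigma,\sigma]$ and nonincreasing in $|r|$. Put $\hat g_r=(\rho*g)_r$ and $p(r)=\int_{-\infty}^r\rho$. Then $p(1-p)\le\sigma\rho$.

For $|r|\le\sigma$ the following hold, together with their tangential derivatives:
$$\hat g=g_0+O(\sigma),\qquad \hat g'=(1-p)g'_-+pg'_++O(\sigma),$$
$$\hat g''=(1-p)g''_-+pg''_+-2\rho B+O(\sigma).$$
By (2.1), the new Ricci tensor is
$$(1-p)\operatorname{Ric}_-+p\operatorname{Ric}_++\rho\,\big(B+\operatorname{tr}_{\hat g}B\,dr^2\big)-p(1-p)Q+O(\sigma),$$
where $Q=|B|^2dr^2+2B^2-(\operatorname{tr}B)B$. Since $B\ge0$, we have $Q\le C(B+\operatorname{tr}_{\hat g}B\,dr^2)$. So the third term dominates the fourth for small $\sigma$.

For $|r|\ge\sigma$ we have $\hat g-g=O(\sigma)$ in $C^2$. We can therefore return to $g$ with a fixed cutoff in $r$. The remaining assertions are clear from the construction. ∎

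**Lemma 2.2** (cf. [GY, Wr]). *Suppose $g_0$ and $g_1$ have $\operatorname{Ric}>0$ and the same $1$-jet along a compact submanifold $S$. There is a function $\chi$ of the distance to $S$, equal to $1$ near $S$ and supported arbitrarily close to $S$, such that $g_0+\tau\chi(g_1-g_0)$ has $\operatorname{Ric}>0$ for all $\tau\in[0,1]$.*

*Proof.* Let $s$ be the distance to $S$. Take a logarithmic cutoff $0\le\chi\le1$, supported in $s\le\varepsilon$, with $|s\chi'|+|s^2\chi''|\le\varepsilon$. We have $g_1-g_0=O(s^2)$, and the Ricci tensor is affine in the second derivatives of the metric. So the new Ricci tensor is $(1-\tau\chi)\operatorname{Ric}(g_0)+\tau\chi\operatorname{Ric}(g_1)+O(\varepsilon)$. ∎

### Cobordisms

The *slopes* of a closed connected cooriented hypersurface $\Sigma$ in a $5$-manifold are its principal curvatures multiplied by $\operatorname{vol}(\Sigma)^{1/4}$. They are scale invariant. In the cone $dr^2+a^2r^2h$ with $\operatorname{vol}h=1$, the level sets have slope $a$.

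An *$(a,a')$-cobordism* is a compact, connected, simply connected $5$-manifold with $\operatorname{Ric}>0$ whose boundary consists of:

- finitely many *incoming* components, possibly none, with all slopes $\le a$ for the inward normal;
- one *outgoing* component, with all slopes $\ge a'$ for the outward normal.

Boundary metrics are specified up to scale. When a group acts, boundary identifications are equivariant.

An $(a,a')$-cobordism remains one if $a$ is increased or $a'$ is decreased. After rescaling, Lemma 2.1 lets us glue an outgoing boundary with slopes $\ge b$ to a homothetic incoming boundary with slopes $\le b$. The result is simply connected by van Kampen's theorem.

For a metric $h$ with $\operatorname{Ric}>0$ on a closed $4$-manifold, define the scale-invariant number
$$\kappa(h)=(\operatorname{vol}h)^{1/4}\big(\tfrac13\min\operatorname{Ric}_h\big)^{1/2}.$$
Let a compact group act. Two invariant metrics are *isotopic* if, up to equivariant diffeomorphism, they are joined by a smooth path of invariant metrics with $\operatorname{Ric}>0$. They are *$a$-isotopic* if also $\kappa>a$ along the path. Isotopic metrics are $a$-isotopic for all small $a$.

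**Lemma 2.3** (necks; cf. Colding–Naber [CN]). *Let $h_0,h_1$ be $a$-isotopic metrics on a closed simply connected $4$-manifold, and let $0<a'<a$. Then there is an equivariant $(a,a')$-cobordism from $h_0$ to $h_1$.*

*Proof.* Normalize the path $h_\tau$ to have volume $1$ and to be constant near its ends. Then $\operatorname{Ric}(h_\tau)>3a^2$. Solve $\Delta_{h_\tau}u_\tau=-\frac12\operatorname{tr}\dot h_\tau$ and pull back by the equivariant flow of $\nabla u_\tau$. This makes $\operatorname{tr}\dot h_\tau=0$.

For $r\in[1,e^L]$ put
$$g=dr^2+f(r)^2h_{\tau(r)},\qquad \tau=\frac{\log r}{L},\qquad f(1)=a,\qquad f'=a-(a-a')\tau .\tag{2.2}$$
Then $a'r\le f\le ar$. By (2.1),
$$\operatorname{Ric}(\partial_r,\partial_r)=-\frac{4f''}{f}-\frac{\tau'^2}4|\dot h|^2\ge\frac{4(a-a')}{aLr^2}-\frac{C}{L^2r^2}.$$
In an orthonormal frame the mixed terms are $O(L^{-1}r^{-2})$. The tangential block is
$$f^{-2}(\operatorname{Ric}_{h_\tau}-3f'^2)+O(L^{-1}r^{-2})\ge cr^{-2},$$
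with $c>0$ independent of large $L$. Hence $\operatorname{Ric}>0$ for all large $L$. The two ends have slopes $a$ and $a'$. ∎

**Remark 2.4.** If a compact manifold with $\operatorname{Ric}>0$ has totally geodesic boundary, we can make the boundary strictly convex while keeping its metric, the symmetry and $\operatorname{Ric}>0$. Replace $g$ by $e^{2\tau u}g$, where $\tau>0$ is small and $u$ is an invariant function with $u=0$ and outward derivative $1$ on the boundary.

## 3. Branching with small loss

**Proposition 3.1.** *Let $k\ge2$ and $0<a'<a<\kappa(S^4)$. There is an $(S^1\times\mu_k)$-equivariant $(a,a')$-cobordism from $k$ round spheres to $S^4$. The incoming spheres are permuted transitively. Each has stabilizer $S^1\times\{1\}$, acting on it in the standard way.*

*Proof.* We use a convex graph in $\mathbb R^6$. Write $w=(w_1,w_2,w_3)\in\mathbb C\times\mathbb C\times\mathbb R$ and let $Z=\{0\}\times\mu_k\times\{0\}$. Choose a smooth positive invariant function $\lambda$ on $\mathbb R^5\setminus Z$, equal to $|w-z|$ near each $z\in Z$ and to $|w|$ near infinity. Put
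$$F(w)=\Lambda\sqrt{|w_1|^2+\delta^2\lambda(w)^2}+\eta\sqrt{1+|w|^2}.$$

The first term is convex near $Z$ and near infinity. On the remaining compact set its Hessian is at least $-\Lambda\delta|\nabla^2\lambda|$, because it is $\Lambda$ times the Euclidean norm of $(w_1,\delta\lambda)$. Given $\Lambda,\eta>0$, we therefore have $\nabla^2F>0$ off $Z$ for small $\delta>0$. There the graph has positive sectional curvature.

Let $E(w)=\Lambda\sqrt{|w_1|^2+\delta^2|w|^2}$. The blow-ups of the graph at $z\in Z$ converge to the graph of $E+\ell_z$, where $\ell_z$ is linear. The blow-downs converge to the graph of $E+\eta|w|$. Both convergences are smooth away from the vertex. Let $L_z,L_\infty\subset S^5$ be the links of these cones.

We claim that each link $L$ is $\operatorname{vol}(L)^{1/4}$-isotopic to the round sphere. Use the links of the graphs of $\tau E+\ell_z$, or of $\tau(E+\eta|w|)$, as $\tau$ decreases from $1$ to $0$. They bound increasing convex subsets of $S^5$, so by Crofton's formula their volumes are at least $\operatorname{vol}L$. For $\tau>0$ they are strictly convex and so have $\sec>1$. For $\tau=0$ we get a great sphere, whose volume exceeds $\operatorname{vol}L$ by Bishop's inequality. This proves the claim.

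As $\eta,\delta\to0$, the volumes of all the links tend to the volume of the link of $\Lambda|w_1|$, which is $(1+\Lambda^2)^{-1/2}\operatorname{vol}S^4$. Choose $\Lambda$, then $\eta$, then $\delta$, so that all these volumes lie in $(a'^4,a^4)$. By the claim and compactness, we can choose
$$\operatorname{vol}(L_z)^{1/4}<a_1<a_2<a,\qquad a'<a_3<\operatorname{vol}(L_\infty)^{1/4}$$
so that $L_z$ is $a_2$-isotopic, and $L_\infty$ is $a_3$-isotopic, to the round sphere.

Cut the graph along very small spheres of equal radius about its singular points, and along a very large sphere about the origin. The rescaled boundary metrics are arbitrarily close to the links $L$, and the slopes are arbitrarily close to $\operatorname{vol}(L)^{1/4}$. We obtain an $(a_1,a_3)$-cobordism. Attach $(a_2,a_1)$-necks equivariantly to its incoming ends and an $(a_3,a')$-neck to its outgoing end. ∎

## 4. Changing topology with small loss

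Let $(Y,g_Y)$ be a closed simply connected $3$-dimensional $T$-manifold with $\operatorname{Ric}\ge2$. A *cap over $Y$* is a compact simply connected $4$-dimensional $T$-manifold with $\operatorname{Ric}>0$ and with a boundary collar equivariantly isometric to
$$d\theta^2+\sin^2\theta\,g_Y,\qquad \theta\le\pi/2,\quad\theta\text{ near }\pi/2 .$$
Two caps over $Y$ glue to a smooth closed manifold with $\operatorname{Ric}>0$.

**Proposition 4.1.** *Let $D_1,D_2,D_3$ be caps over $Y$, and put $X_{ij}=D_i\cup_YD_j$. There is $a_0>0$ such that for all $0<a'<a<a_0$ there is a $T$-equivariant $(a,a')$-cobordism from $X_{12}\sqcup X_{23}$ to $X_{13}$.*

*Proof.* **Step 1: degenerating $X_{ij}$ to a suspension.** Fix $\delta_0<\pi/2$ inside all three collars. Let $D_i^\circ$ be $D_i$ with $\{\theta>\delta_0\}$ removed. Suppose
$$0<\delta\le\delta_0,\qquad0<\epsilon\le1,\qquad\epsilon\cos\delta\le\cos\delta_0 .$$
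Consider the band
$$d\theta^2+\epsilon^2\sin^2\theta\,g_Y,\qquad\delta\le\theta\le\pi-\delta ,\tag{4.1}$$
which has $\operatorname{Ric}\ge3$. Attach $D_i^\circ$ and $D_j^\circ$ to its ends, with lengths multiplied by $\epsilon\sin\delta/\sin\delta_0\le1$. At each seam,
$$B=\frac{\epsilon^{-1}\cos\delta_0-\cos\delta}{\sin\delta}\ge0 .$$
Let $h^{ij}_{\delta,\epsilon}$ be a sufficiently fine smoothing given by Lemma 2.1. We use the same smoothing near $D_i^\circ$ for every $j$. For $(\delta,\epsilon)=(\delta_0,1)$ the unsmoothed metric is the original metric of $X_{ij}$.

Put $\epsilon_0=\cos\delta_0$ and $\omega=\frac43\operatorname{vol}Y$. As $\delta\to0$, the volumes of the band and of $h^{ij}_{\delta,\epsilon}$ both tend to $\omega\epsilon^3$. For $\epsilon\le\epsilon_0$, follow the parameter path
$$(\delta_0,1)\to(\delta_0,\epsilon_0)\to(\delta,\epsilon_0)\to(\delta,\epsilon),$$
smoothing the whole compact family at once.

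On the first two legs, the volume and the Ricci curvature have positive lower bounds independent of $\delta$. So $\kappa>a_0$ there, for some fixed $a_0>0$ with $a_0^4<\omega\epsilon_0^3$.

Given $a<a_0$, define $\epsilon$ by $\omega\epsilon^3=a^4$. For small $\delta$, all pieces on the third leg have $\operatorname{Ric}\ge3$, and the volume is at least $a^4-o(1)$. We conclude:

(∗) *For each $a_2<a$ and all small $\delta$, the metric $h^{ij}_{\delta,\epsilon}$ is $a_2$-isotopic to $X_{ij}$. As $\delta\to0$, it has $\operatorname{Ric}\ge3-o(1)$ and volume $a^4+o(1)$.*

**Step 2: a spherical pair of pants.** Let $O(4)$ act on the unit sphere $S^5$, fixing a great circle with arclength parameter $x$. We call this circle the axis. Choose $R\in(0,\pi/2)$ with $a\cos R>a'$. For $0<d\ll R$, let
$$\Pi=\overline{B_R(0)}\setminus\big(B_{d/2}(-d)\cup B_{d/2}(d)\big),$$
where the centers lie on the axis. The axis meets $\Pi$ in the segments
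$$I_1=[-R,-3d/2],\qquad I_2=[-d/2,d/2],\qquad I_3=[3d/2,R].$$

On each $I_i$ there is a function $f_i>0$ with $f_i''<0$ and $|f_i'|<1$ which, near each endpoint, equals the sine of the distance to the center of the corresponding boundary sphere. On $I_2$, smooth the concave corner of $\sin(d-|x|)$. On $I_3$, take $\sin(x-d\zeta(x))$, where $\zeta$ is a fixed cutoff equal to $1$ for $x\le R/3$ and to $0$ for $x\ge2R/3$. This works for small $d$, which we now fix. Finally put $f_1(x)=f_3(-x)$.

The metric
$$g_i=dx^2+f_i(x)^2\big(d\theta^2+\sin^2\theta\,g_{S^3}\big)$$
has $\operatorname{Ric}>0$, and $\{\theta=0\}$ is a geodesic. Identify a neighborhood of this geodesic $O(4)$-equivariantly with a neighborhood of $I_i$, using Fermi coordinates. Then $g_i$ and the round metric have the same $1$-jet along $I_i$. Near the endpoints they coincide, because there $g_i$ is the round metric in polar coordinates about the relevant center.

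By Lemma 2.2, $\Pi$ carries an $O(4)$-invariant metric with $\operatorname{Ric}>0$ that is unchanged near $\partial\Pi$ and equals $g_i$ on a tube $\{\theta\le\theta_0\}$ about each $I_i$.

**Step 3: inserting the caps.** Off the axis, this invariant metric is a warped product $\bar g+\varphi^2g_{S^3}$ over a simply connected surface. Replace the fiber $(S^3,g_{S^3})$ by $(Y,\epsilon^2g_Y)$. The new fiber has $\operatorname{Ric}\ge2$, so the Ricci curvature remains positive. The $i$-th tube now has the metric
$$dx^2+f_i^2\big(d\theta^2+\epsilon^2\sin^2\theta\,g_Y\big),\qquad0<\theta\le\theta_0 .$$

For $\delta\ll\theta_0$, replace the expression in parentheses by the corresponding part $h$ of $h^{ij}_{\delta,\epsilon}$, namely the part containing $D_i^\circ$. Nothing changes near $\theta=\theta_0$. The Ricci tensor of $dx^2+f_i^2h$ has the two blocks
$$-4f_i''/f_i\qquad\text{and}\qquad\operatorname{Ric}_h-(f_if_i''+3f_i'^2)h .$$
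Since $f_i''<0$ and $\max|f_i'|<1$, both are positive for small $\delta$, by (∗). We obtain a smooth compact $T$-manifold with $\operatorname{Ric}>0$. It is simply connected by van Kampen's theorem.

Near the boundary the metric is $dr^2+\sin^2r\,h^{ij}_{\delta,\epsilon}$. The two inner components have $ij=12,23$ and $r=d/2$. The outer one has $ij=13$ and $r=R$. As $\delta\to0$, their slopes tend to $a\cos(d/2)$ and $a\cos R$ respectively. Fix
$$a\cos(d/2)<a_1<a_2<a,\qquad a'<a_3<a\cos R.$$
For small $\delta$ we have an $(a_1,a_3)$-cobordism. By (∗), we may attach $(a_2,a_1)$-necks from $X_{12}$ and $X_{23}$, and an $(a_3,a')$-neck to $X_{13}$. ∎

## 5. A cobordism that shears the torus action

Let $X\cong\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$ be the $S^2$-bundle over $S^2$ associated with the Hopf bundle. Give it the connection metric
$$du^2+\sin^2u\,d\phi^2+\varrho^2\Big(dv^2+\sin^2v\,\big(d\psi+\tfrac{1-\cos u}{2}\,d\phi\big)^2\Big).\tag{5.1}$$
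Here $u,v\in[0,\pi]$, and $T$ translates the angles $\phi,\psi\in\mathbb R/2\pi\mathbb Z$.

A connection metric whose compact base and fiber have $\operatorname{Ric}>0$ has $\operatorname{Ric}>0$ once the fibers are small enough. This holds uniformly in compact families [Be, 9.70]. Apply this to $X$, and to the associated bundle with fiber $S^3\subset\mathbb C\times\mathbb R^2$, and fix a small $\varrho$.

In the latter bundle, $X$ is the fixed set of a reflection. So $X$ is the totally geodesic boundary of a hemisphere bundle. By Remark 2.4:

(F) *$X$ is the outgoing boundary, with positive slopes, of a $T$-equivariant cobordism with no incoming boundary.*

The map $\iota(u,v,\phi,\psi)=(\pi-u,v,-\phi,\psi+\phi)$ is an isometry of (5.1). It satisfies
$$\iota\circ(s,t)=(s^{-1},st)\circ\iota\qquad\text{for }(s,t)\in T.\tag{5.2}$$

**Proposition 5.1.** *There are caps $D,D'$ over the same $Y$ such that $D\cup D$ is $T$-equivariantly isotopic to $S^4$, and $D\cup D'$ is $T$-equivariantly isotopic to $X$.*

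*Proof.* We first deform a product metric on $S^2\times S^2$, with cone angles, until it contains a round hemisphere. We then remove the cone angles and twist the bundle.

**Step 1: an explicit family.** We use the Riemannian de Sitter C-metric of general relativity (see [PD]). For small $c>0$, let $A(x)=x-x^3-c$, with positive roots $x_1<x_2<1$. As $c\to0$, we have $x_1\to0$ and $x_2\to1$. Put $\beta=2/A'(x_1)$. On $[x_1,x_2]^2\times T$ define
$$g_1=\frac{dx^2}{A(x)}+\beta^2A(x)\,d\phi^2,\qquad g_2=\frac{dy^2}{A(y)}+\beta^2A(y)\,d\psi^2 .$$
Each factor closes smoothly at $x_1$. At $x_2$ it has cone angle $2\pi b$, where $b=|A'(x_2)|/A'(x_1)$.

For $\alpha\ge0$ let $\Omega=x+y+\alpha$ and $G_\alpha=\Omega^{-2}(g_1+g_2)$. With derivatives taken in $g=g_1+g_2$,
$$\operatorname{Ric}(G_\alpha)=\operatorname{Ric}(g)+\frac{2\nabla^2\Omega}{\Omega}+\Big(\frac{\Delta\Omega}{\Omega}-\frac{3|\nabla\Omega|^2}{\Omega^2}\Big)g .$$
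The Gauss curvature of $g_1$ is $3x$. Also $\nabla^2x=\frac12A'(x)g_1$ and $|\nabla x|^2=A(x)$. So the Ricci eigenvalue of $G_\alpha$ along the first factor is
$$3x\Omega^2+\big(2A'(x)+A'(y)\big)\Omega-3A(x)-3A(y)=6c+3\alpha\,(1-y^2+2xy+\alpha x)>0 .$$
The other eigenvalue is obtained by exchanging $x$ and $y$. Hence $(1+\alpha)^2G_\alpha$, for $\alpha\in[0,\infty]$, is a compact path with $\operatorname{Ric}>0$ joining $g_1+g_2$ to $G_0$.

Near the corner $(x_1,x_1)$, use the coordinates
$$w=\Big(\sqrt{\tfrac{x-x_1}{2x_1}}\,e^{i\phi},\ \sqrt{\tfrac{y-x_1}{2x_1}}\,e^{i\psi}\Big)\in\mathbb C^2 .$$
Then $x+y=2x_1(1+|w|^2)$. Also $A(x)=2x_1A'(x_1)|w_1|^2P(|w_1|^2)$, where $P$ is a quadratic polynomial with $P(0)=1$ and $P\to1$ as $c\to0$. It follows that $2x_1G_0$ converges smoothly on $\{|w|\le3\}$ to the round metric $4|dw|^2/(1+|w|^2)^2$.

Fix $c$ small. Linear interpolation with a cutoff in $|w|$ then extends our path, keeping $\operatorname{Ric}>0$, to a metric that is exactly round on $\{|w|\le2\}$, with equator $\{|w|=1\}$. We may assume that $x_2>2/3$ and that $\{|w|\le3\}\subset\{x,y<1/3\}$.

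All metrics of this path have the form
$$\bar g+f_1^2d\phi^2+f_2^2d\psi^2,\tag{5.3}$$
with $\bar g$ a metric on the square. They are locally smooth after dividing $f_1$ by $b$ near $x=x_2$, and $f_2$ by $b$ near $y=x_2$. In particular their curvature is uniformly bounded, and $\operatorname{Ric}\ge3\lambda$ for some $\lambda>0$.

**Step 2: shrinking the circles.** The Ricci tensor of (5.3) is block diagonal. With derivatives taken in $\bar g$, its horizontal block and its two vertical eigenvalues are
$$\operatorname{Ric}_{\bar g}-\frac{\nabla^2f_1}{f_1}-\frac{\nabla^2f_2}{f_2},\qquad-\frac{\Delta f_i}{f_i}-\frac{\langle\nabla f_1,\nabla f_2\rangle}{f_1f_2}.\tag{5.4}$$
The terms $\nabla^2f_i/f_i$ and $\langle\nabla f_1,\nabla f_2\rangle/(f_1f_2)$ are components of the curvature tensor, so they are bounded.

Suppose we replace $f_i$ by $\Phi_i(f_i)$, where $\Phi_i$ is concave and $\vartheta_i=f_i\Phi_i'/\Phi_i\in[1-\eta,1]$. Then
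$$-\frac{\nabla^2\Phi_i(f_i)}{\Phi_i(f_i)}\ge-\vartheta_i\frac{\nabla^2f_i}{f_i},\qquad\nabla\log\Phi_i(f_i)=\vartheta_i\nabla\log f_i .$$
By (5.4), the lower Ricci bound drops by at most $C\eta$, with $C$ independent of the $\Phi_i$. Fix $\eta\in(0,1)$ with $C\eta<\lambda/2$. Take it small enough that the same operation also preserves $\operatorname{Ric}>0$ on the round $S^4$ and on its equator $S^3$.

Choose a smooth $m>0$ with $m=1$ on $[x_1,1/3]$ and $m=b^{1/\eta}$ on $[2/3,x_2]$. Put $m_1=m(x)$, $m_2=m(y)$, and replace $f_i$ by
$$\tilde f_i=f_i\,\big(m_i^2+f_i^2/\sigma_i^2\big)^{-\eta/2}.\tag{5.5}$$
Near each side on which $f_i$ vanishes, $\tilde f_i/f_i$ is a smooth function of $f_i^2$. Its value is $1$ on the side at $x_1$ and $1/b$ on the side at $x_2$. So the new metrics are smooth on $S^2\times S^2$.

Where $m_i$ is constant, (5.5) has the form just considered. Indeed $\vartheta_i=1-\eta f_i^2/(\sigma_i^2m_i^2+f_i^2)$, and $\Phi_i'=\vartheta_i\cdot\Phi_i/f_i$ is a product of positive decreasing functions.

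Where $m_i$ varies, $f_i$ is bounded below. There $\tilde f_i=e^{u_i}\sigma_i^\eta f_i^{1-\eta}$, with $u_i\to0$ smoothly as $\sigma_i\to0$. The function $\sigma_i^\eta f_i^{1-\eta}$ again has the form considered, and the factor $e^{u_i}$ changes (5.4) by $o(1)$. This includes the term $\langle\nabla u_i,\nabla f_j\rangle/f_j$, which is a component of the four-dimensional Hessian of $u_i$.

Thus $\operatorname{Ric}\ge2\lambda$ along the whole path, for all small $\sigma_1,\sigma_2$. Fix $\sigma_1$. Note that $\sup\tilde f_2\to0$ as $\sigma_2\to0$.

**Step 3: twisting.** Choose a smooth $\zeta(x)$ equal to $0$ for $x\le1/3$ and to $1$ for $x\ge2/3$. Replace $d\psi$ by $d\psi+\zeta\,d\phi$. This gives a path of smooth $T$-invariant metrics on $X$. Outside the strip $1/3\le x\le2/3$, the local geometry is unchanged.

On the strip put $F=\zeta'\,dx\wedge d\phi$. By the standard circle bundle formulas over the base $\bar g+\tilde f_1^2d\phi^2$, the vertical, horizontal and mixed Ricci components change respectively by
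$$\tfrac14\tilde f_2^2F_{jk}F_{jk},\qquad-\tfrac12\tilde f_2^2F_{ik}F_{jk},\qquad\tfrac12\tilde f_2\big(\nabla_jF_{ij}+3F_{ij}\nabla_j\log\tilde f_2\big).$$
The base does not depend on $\sigma_2$. The last term involves $\nabla\log\tilde f_2$ only through $\langle\nabla x,\nabla\log\tilde f_2\rangle$. On the strip $\nabla x\perp\nabla y$, so this equals $-\vartheta_2\langle\nabla x,\nabla\log\Omega\rangle$, which is bounded. All the changes are therefore $O(\sup\tilde f_2)$. Fix $\sigma_2$ so that their total norm is less than $\lambda$.

**Step 4: the two ends of the path.** The end coming from $g_1+g_2$ is a connection metric with positively curved base and fiber. Scaling down its fibers does not lower the untwisted Ricci bound and does not increase the errors of Step 3. So it preserves $\operatorname{Ric}>0$. Once the fibers are small, deform the base and the fiber conformally to round spheres, and deform the connection linearly. This gives an isotopy to (5.1).

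At the other end, the region $\{|w|\le2\}$ agrees with a region of the sphere $\tilde S$ obtained from a round $4$-sphere by (5.5) with $m_i\equiv1$. Letting $\sigma_i\to\infty$ shows that $\tilde S$ is isotopic to $S^4$. Reflection in the equator is still an isometry of $\tilde S$. So the equator is totally geodesic, and by the choice of $\eta$ its metric $g_Y$ has $\operatorname{Ric}>0$.

Rescale so that $\operatorname{Ric}(g_Y)\ge2$. In normal coordinates along the equator, the metric has the same $1$-jet as $dr^2+\cos^2r\,g_Y$, which has $\operatorname{Ric}\ge3$. Apply Lemma 2.2, with the same cutoff in $\tilde S$ and in $X$, to make the metric equal to this model near the equator. The equator now cuts $\tilde S$ into two copies of a cap $D$. It cuts $X$ into $D$ and a second cap $D'$. ∎

**Proposition 5.2.** *There is $a_*>0$ such that for all $0<a'<a<a_*$ there is a $T$-equivariant $(a,a')$-cobordism from $S^4$ to a round sphere on which $(s,t)\in T$ acts as the standard element $(s,st)$.*

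*Proof.* Pick $a''\in(a',a)$. Apply Proposition 4.1 to the triples $(D,D,D')$ and $(D,D',D)$, and attach the necks provided by Proposition 5.1. If $a$ is below a fixed threshold, we obtain

- an $(a,a'')$-cobordism from $S^4\sqcup X$ to $X$, and
- an $(a'',a')$-cobordism from $X\sqcup X$ to $S^4$.

Take the threshold smaller than the slopes in (F), and use (F) to fill one incoming copy of $X$ in each. This gives cobordisms $W_1$ from $S^4$ to $X$ and $W_2$ from $X$ to $S^4$.

Glue $W_1$ to $W_2$ by $\iota$, and let $(s,t)$ act on $W_2$ as $(s^{-1},st)$. By (5.2) the actions match. Complex conjugation in the first coordinate of the outgoing sphere turns $(s^{-1},st)$ into $(s,st)$. ∎

## 6. Proof of Theorem A

Let $\Gamma_j=\mu_{j!}$, so that $\Gamma=\bigcup_j\Gamma_j\cong\mathbb Q/\mathbb Z$. Let $N_1$ be a strictly convex geodesic ball in $S^5$, with center $o$. Choose a strictly decreasing sequence $a_j\to a_\infty>0$, with $a_1$ smaller than $a_*$, than $\kappa(S^4)$, and than the slope of $\partial N_1$.

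We construct compact simply connected $\Gamma_j$-manifolds $N_j$. The boundary of $N_j$ will be a round sphere with slopes $\ge a_j$, on which $\gamma\in\Gamma_j$ acts as $(\gamma,1)$. Each new piece is scaled to fit the previous one. We postpone smoothing the seams between pieces until the end.

Given $N_j$, subdivide $[a_{j+1},a_j]$ into as many intervals as there are cobordisms in the following steps.

1. Attach a neck (2.2) with round cross-sections and length $\ell_j\ge j+\operatorname{diam}N_j$. Call the result $N_j'$.

2. Take the cobordism of Proposition 3.1 with $k=j+1$. Let $\gamma\in\Gamma_{j+1}$ act on it as $(\gamma,\gamma^{j!})\in S^1\times\mu_{j+1}$. The incoming spheres are permuted transitively, and the stabilizer $\Gamma_j$ acts as $(\gamma,1)$. So we can fill them equivariantly with $\Gamma_{j+1}\times_{\Gamma_j}N_j'$.

3. If $\gamma$ acts on the outgoing sphere as $(\gamma,\gamma^m)$, attaching the cobordism of Proposition 5.2 changes the action to $(\gamma,\gamma^{m+1})$. Do this $(j+1)!-j!$ times. The action becomes $(\gamma,1)$.

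This defines $N_{j+1}$, with a $\Gamma_j$-equivariant inclusion $N_j\subset N_{j+1}$.

The union $N=\bigcup_jN_j$ is simply connected and carries an action of $\Gamma$. It is complete, because a path from $o$ that leaves the compact set $N_j'$ has length at least $j$. If $\gamma\in\Gamma_{i+1}\setminus\Gamma_i$, then $\gamma N_i\cap N_i=\emptyset$. Hence $\gamma N_j\cap N_j=\emptyset$ for every $\gamma\notin\Gamma_j$, and the action is properly discontinuous.

The neck in step 1 has $f'\ge a_\infty$, so its volume is at least $a_\infty^4\ell_j^5/5$. It lies within distance $2\ell_j$ of $o$. Therefore
$$\limsup_{r\to\infty}r^{-5}\operatorname{vol}B_r(o)>0 .\tag{6.1}$$

The seams are compact, disjoint and locally finite. Smooth them $\Gamma$-equivariantly by Lemma 2.1, changing lengths by a factor of at most $2$. The result is a smooth complete metric with $\operatorname{Ric}>0$ that still satisfies (6.1). By Bishop–Gromov monotonicity, it has Euclidean volume growth.

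Finally, let $q\in\mathbb Q$ act on $N\times\mathbb R$ by
$$q\cdot(p,t)=(e^{2\pi iq}p,\ t+q).$$
This action is free. If $q$ moves $N_j\times[-R,R]$ to a set meeting it, then $q\in\frac1{j!}\mathbb Z$ and $|q|\le2R$. So the action is properly discontinuous. The quotient is an open $6$-manifold with $\operatorname{Ric}\ge0$, fundamental group $\mathbb Q$, and universal cover $N\times\mathbb R$. For $n>6$, multiply by $\mathbb R^{n-6}$. ∎

## 7. Proof of Theorem B

In this section $(N,o)$ is any complete $n$-manifold with $\operatorname{Ric}\ge0$ and Euclidean volume growth with constant $v$. We prove a statement that does not require discreteness.

**Theorem 7.1.** *If $\Lambda\le\operatorname{Isom}(N)$ is nilpotent of class at most $c$, then its center has index at most $C(n,v,c)$.*

Let $\mathcal M$ be the compact class of pointed Gromov–Hausdorff limits of complete $n$-manifolds with $\operatorname{Ric}\ge0$ and $\operatorname{vol}B_1\ge v$. It contains all rescalings and all asymptotic cones of $N$. For an isometry $g$ of a space with base point $o$, put
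$$D_r(g)=r^{-1}\max\{d(p,gp):d(o,p)\le r\}.$$
Then $D_r(gh)\le D_r(g)+D_r(h)$ and $D_r(g^{-1})=D_r(g)$. Moreover $D_r$ is continuous under pointed convergence of spaces with isometries. We use two known results.

**No small subgroups** [PR, Theorem 0.8]. There is $\varepsilon=\varepsilon(n,v)\in(0,\frac12)$ such that every nontrivial group of isometries of a space in $\mathcal M$ contains an element with $D_1>\varepsilon$.

**Cone structure** ([CC]; see also [HH, §4]). Every asymptotic cone of $N$ has the form $\mathbb R^k\times C$, based at $(0,\text{vertex})$, where $C$ is a metric cone without lines. Its isometries have the form $(u,\xi)\mapsto(Au+b,\varphi\xi)$, with $A\in O(k)$ and $\varphi$ fixing the vertex.

**Lemma 7.2.** *Let $K$ be a nilpotent group of class at most $c$ consisting of isometries of a space in $\mathcal M$ that fix the base point. Then its center has index at most $C(n,v,c)$.*

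*Proof.* On $K$ the function $D_1$ is conjugation invariant, so $D_1([g,h])\le2D_1(g)$.

Let $g$ be noncentral. Repeatedly replace it by a noncentral commutator $[g,h]$, as long as one exists. After fewer than $c$ steps we reach a noncentral $g'$ such that every $[g',h]$ is central. Then $h\mapsto[g',h]$ is a homomorphism with nontrivial image, and $D_1\le2^cD_1(g)$ on this image. Hence $D_1(g)>2^{-c}\varepsilon$.

Representatives of distinct cosets of the center are therefore $2^{-c}\varepsilon$-separated as maps of the closed unit ball. By Bishop–Gromov, this ball has a $(2^{-c}\varepsilon/5)$-net of cardinality at most $m=m(n,v,c)$. Approximating isometries by self-maps of the net bounds the index by $m^m$. ∎

The next lemma says that the number of iterations an isometry needs to become visible at scale $r$ grows only slightly faster than $r$.

**Lemma 7.3.** *There are an integer $L>5$ and $r_0>0$ with the following property. If $r\ge r_0$, $g\in\operatorname{Isom}(N)$ and $D_r(g)\ge\varepsilon$, then $D_{Lr}(g^j)\ge\varepsilon$ for some $1\le j\le5L$.*

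*Proof.* Choose $L>5$ such that every base-point-fixing isometry $\ell$ of a space in $\mathcal M$ satisfies
$$\max_{1\le j\le L}D_1(\ell^j)\le\varepsilon\ \Longrightarrow\ D_1(\ell)\le\varepsilon/2 .\tag{7.1}$$
Such an $L$ exists. Otherwise compactness would produce a nontrivial cyclic group on which $D_1\le\varepsilon$.

Suppose no $r_0$ works. Passing to a limit gives an isometry $g(u,\xi)=(Au+b,\varphi\xi)$ of an asymptotic cone with
$$D_1(g)\ge\varepsilon,\qquad D_L(g^j)\le\varepsilon\quad(1\le j\le5L).$$
Let $\ell(u,\xi)=(Au,\varphi\xi)$. Comparing the displacements of $(u,\xi)$ and $(-u,\xi)$ shows that $D_L(\ell^j)\le D_L(g^j)$. Since $\ell$ commutes with dilations, $D_1(\ell^j)=D_L(\ell^j)\le\varepsilon$ for $j\le5L$.

By (7.1), $|b|\ge D_1(g)-D_1(\ell)\ge\varepsilon/2$. Also $\|A^j-I\|\le\varepsilon<\frac12$ for $j\le5L$. So $g^{5L}$ moves the base point by
$$\Big|\sum_{j=0}^{5L-1}A^jb\Big|\ge\frac{5L}2|b|>L\varepsilon .$$
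This contradicts $D_L(g^{5L})\le\varepsilon$. ∎

**Lemma 7.4.** *If $x,y\in\operatorname{Isom}(N)$ and $z=[x,y]$ commutes with $x$ and $y$, then $z$ has finite order.*

*Proof.* Fix a nonprincipal ultrafilter. A sequence $r_i\to\infty$ determines an asymptotic cone. Let $K$ be the group of limits of sequences $h_i\in\langle x,y\rangle$ with $d(o,h_io)/r_i\to0$. It fixes the base point and has class at most $2$. By Lemma 7.2, its center has index at most an integer $C$ independent of $(r_i)$. In particular, $K$ has only finitely many commutators.

Put $m=C!$. The limit of $x^m$ is central in $K$, so $z^m=[x^m,y]$ has trivial limit. This holds for every sequence $(r_i)$, so $D_r(z^m)\to0$ as $r\to\infty$. Replacing $x$ by $x^m$, we may assume $D_r(z)\to0$. We show that then $z=1$.

Suppose not. Some power $z^{k_0}$ with $k_0\ge1$ has $D_{r_0}>\varepsilon$. Put $r_i=L^ir_0$. By Lemma 7.3 there are positive integers $k_i$ with
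$$D_{r_i}(z^{k_i})\ge\varepsilon,\qquad k_i\le(5L)^ik_0.$$
Since $L>5$, we have $k_i/r_i^2\to0$.

For $t\in(0,\varepsilon)$, let $j_i\le k_i$ be the least positive integer with $D_{r_i}(z^{j_i})\ge t$. Since $D_{r_i}(z)\to0$, we have $D_{r_i}(z^{j_i})\to t$. Write $j_i=p_i^2+q_i$ with $0\le q_i\le2p_i$. Then $p_i/r_i\to0$, $q_i/r_i\to0$, and
$$z^{j_i}=[x^{p_i},y^{p_i}]\,[x^{q_i},y].$$
So in the group $K$ associated with $(r_i)$, every $t\in(0,\varepsilon)$ is the value of $D_1$ on a product of two commutators. There are only finitely many such products, a contradiction. ∎

*Proof of Theorem 7.1.* First we show that $[g,h]$ has finite order for all $g,h\in\Lambda$. The finitely generated nilpotent group $H=\langle g,h\rangle$ has a torsion-free subgroup $H_0$ of finite index. If $H_0$ were nonabelian, we could take a noncentral $x$ in its second center and some $y$ with $[x,y]\ne1$, contradicting Lemma 7.4. So $H$ is virtually abelian. Then $H/\operatorname{Tor}H$ is abelian, because roots are unique in torsion-free nilpotent groups. Thus $[g,h]$ has finite order.

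Now fix an asymptotic cone as above. Taking limits of constant sequences gives a homomorphism $\rho$ from $\Lambda$ to the isometries of the cone that fix the base point. Its kernel is torsion-free, since a nontrivial finite subgroup contains an element with $D_r>\varepsilon$ at every scale $r$.

If $\rho(g)$ is central in $\rho(\Lambda)$, then each $[g,h]$ is a torsion element of $\ker\rho$. So $g$ is central in $\Lambda$. Apply Lemma 7.2 to $\rho(\Lambda)$. ∎

*Proof of Theorem B.* By Kapovitch–Wilking [KW, Corollary 4], $\pi_1(M)$ has a nilpotent subgroup $\Lambda$ of index at most $C(n)$ whose finitely generated subgroups have nilpotent bases of length at most $n$. In particular, $\Lambda$ has class at most $n$, and its finitely generated subgroups are generated by $n$ elements.

By Theorem 7.1, the center $Z$ of $\Lambda$ has index at most $C(n,v)$ in $\pi_1(M)$. The torsion-free rank of $Z$ and all its $p$-ranks are at most $n$. So its divisible hull embeds in $\mathbb Q^n\oplus(\mathbb Q/\mathbb Z)^n$. ∎

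## 8. Proof of Theorem C

Necessity is Theorem B. For sufficiency we need a way to make actions free.

**Lemma 8.1.** *If $P$ is closed with $\operatorname{Ric}>0$, then $\mathbb R^3\times P$ has a complete $\operatorname{Isom}(P)$-invariant metric with $\operatorname{Ric}>0$ and Euclidean volume growth.*

*Proof.* Apply Remark 2.4 to the product of a round $3$-hemisphere with $P$. Its boundary $(S^2\times P,h)$ has $\operatorname{Ric}>0$. Attach the end $dr^2+f(r)^2h$, $r\ge0$, where $f(0)=1$, $f''<0$ and $\epsilon\le f'\le2\epsilon$. For small $\epsilon$ this end has $\operatorname{Ric}>0$, and Lemma 2.1 applies. ∎

Taking $P=SU(l)$, we obtain for every compact Lie group $K$ a simply connected manifold $V_K$ as in the lemma on which $K$ acts freely.

Let $G$ have a finite-index subgroup $A\le\mathbb Q^k\oplus(\mathbb Q/\mathbb Z)^k$. We may assume that $A$ is normal. With $N$ as in Theorem A, the group $A$ acts freely and properly discontinuously on
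$$V=(N\times\mathbb R)^k\times(N\times V_{S^1})^k .$$

We pass to $G$ by induction of actions (cf. [Wi]). The group $G$ acts by right translation on
$$V'=\{F:G\to V\mid F(ag)=aF(g)\text{ for all }a\in A,\ g\in G\}\cong V^{[G:A]} .$$
The subgroup $A$ acts on each factor through an automorphism of $A$, hence freely and properly discontinuously. Therefore $G$ acts freely and properly discontinuously on $V'\times V_{G/A}$. This manifold is simply connected and has $\operatorname{Ric}\ge0$ and Euclidean volume growth. The quotient is open and has fundamental group $G$. ∎

**Remarks.**

1. The quotient of $N\times\mathbb R^3\times SU(2)$ by $\mathbb Q/\mathbb Z$ is an $11$-dimensional counterexample with $\operatorname{Ric}>0$ and torsion fundamental group.
2. The index in Theorem B must depend on $v$ in general. In [BNS3] there are closed manifolds of a fixed dimension with $\operatorname{Ric}>0$ whose fundamental groups have no abelian subgroups of uniformly bounded index. Apply Lemma 8.1 to their universal covers.
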